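\documentclass[12pt, a4paper]{amsart}

\usepackage[hmargin=30mm, vmargin=25mm, includefoot, twoside]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\U}{\mathcal U}
\newcommand{\Pt}{\mathcal P}
\newcommand{\Nd}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\diam}{\mathrm{diam}}

\begin{document}

\title[Expanders as the only obstruction]{A Banach space for which expanders are the only obstruction to coarse embeddability}
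\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a separable reflexive Banach space into which a metric space with bounded geometry coarsely embeds if and only if it does not weakly contain an expander. This Banach space has Kasparov and Yu's Property (H). Consequently, a countable group coarsely embeds into a Banach space with Property (H) exactly when it weakly contains no expander.

The key step is a linearisation theorem for arbitrary metric spaces: a space without weighted expanders coarsely and equivariantly embeds into a Banach space which embeds into $L^1$ with average distortion $3$. As a by-product, we obtain a Banach space with Property (H) whose unit sphere does not uniformly embed into a Hilbert space.
\end{abstract}

\maketitle

\parskip 4pt

\section{Introduction}

Coarse embeddings into Banach spaces are a principal source of theorems about Roe algebras. An embedding into a Hilbert space gives the coarse Baum--Connes conjecture \cite{Yu}. An embedding of a group into a Banach space with Property (H) gives the strong Novikov conjecture \cite{KY}. An embedding into an $L^p$-space was shown in \cite{LSZ} to give rigidity of the Roe algebra, before rigidity was proved in general \cite{BBFKVW,MV}.

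In each case expanders obstruct the embedding, and it was long asked whether they are the only obstruction among spaces with bounded geometry. Arzhantseva and Tessera \cite{AT15} showed that they are not, when the target is a Hilbert space, an $L^p$-space or any uniformly curved space. This leaves the following problem, which we solve in this paper.

\begin{problem}\label{problem}
\leavevmode
\begin{enumerate}
\item Is there a Banach space which coarsely contains exactly those bounded geometry spaces that do not weakly contain an expander?
\item Which bounded geometry spaces, and which countable groups, coarsely embed into a Banach space with Property (H)?
\end{enumerate}
\end{problem}

To describe what was known, consider the following conditions on a metric space with bounded geometry (see Section~\ref{sec:prelim} for definitions):
\begin{itemize}
\item[(B)] It coarsely embeds into a Hilbert space.
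\item[(C)] It coarsely embeds into an $L^p$-space with $1\leq p<\infty$.
\item[(S)] It coarsely embeds into a Banach space whose unit sphere uniformly embeds into a Hilbert space.
\item[(H)] It coarsely embeds into a Banach space with Property (H).
\item[(W)] It does not weakly contain an expander.
\item[(E)] None of its sparse subspaces consists of ghostly measured asymptotic expanders.
\end{itemize}
The implication (C)$\Rightarrow$(S) comes from the Mazur map, and (S)$\Rightarrow$(H) is a recent theorem of Cheng, Wang and Zhang \cite{CWZ}. Kasparov and Yu asked whether $c_0$ has Property (H), which would have made (H) automatic. The answer is negative \cite{CCW,BGLMPS}. In fact Braga, Gartland, Lancien, Motakis, Perneck\'a and Schlumprecht \cite{BGLMPS} proved that coarsely embedded expanders rule out Property (H). Condition (E) is due to Li, \v{S}pakula and Zhang \cite{LSZ}, who proved (C)$\Rightarrow$(E) and, building on \cite{AT15}, that the converse fails. Our results complete the picture as follows:
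\[
\text{(B)}\Longrightarrow\text{(C)}\Longrightarrow\text{(S)}\Longrightarrow\text{(H)}\Longleftrightarrow\text{(W)}\Longleftrightarrow\text{(E)},\qquad \text{(H)}\not\Rightarrow\text{(S)}.
\]

The link between (W) and (H) is the notion of average distortion, studied by Rabinovich \cite{Rab} and Naor \cite{Naor}.

\begin{defn}\label{defn:average}
A normed space $V$ \emph{embeds into $L^1$ with average distortion $D$} if for every finite set $T\subseteq V$ and every random vector $f$ with values in $T$ there is a $1$-Lipschitz map $\Phi\colon T\to L^1$ such that
\[
\E\|\Phi(f)-\Phi(f')\|\geq \tfrac1D\,\E\|f-f'\|,
\]
where $f'$ is an independent copy of $f$. We then say briefly that $V$ \emph{has average distortion $D$}.
\end{defn}

Here is our main theorem.

\begin{introthm}\label{thm:A}
There is a separable reflexive Banach space $\U$ with Property (H) such that the following are equivalent for every metric space $X$ with bounded geometry:
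\begin{enumerate}
\item $X$ does not weakly contain an expander;
\item no sparse subspace of $X$ consists of ghostly measured asymptotic expanders;
\item $X$ coarsely embeds into a Banach space with finite average distortion;
\item $X$ coarsely embeds into $\U$;
\item $X$ coarsely embeds into a Banach space with Property (H), or merely with rational Property (H).
\end{enumerate}
\end{introthm}

Coarse embeddability into $L^1$ is equivalent to (B). So the equivalence of (1) and (3) says that the question answered negatively in \cite{AT15} has a positive answer once $L^1$ is replaced by Banach spaces which embed into $L^1$ on average.

The proof has two steps. The first, and main, step produces a Banach space from a metric space. It needs no bounded geometry, provided that expanders are allowed to have weights and unbounded valency.

\begin{defn}\label{defn:weighted}
Let $X$ be a metric space and $r,\kappa>0$. A probability measure $m$ on $X$ is \emph{$(r,\kappa)$-expanding} if there is a symmetric measure $\pi$ on $\{(x,y):d(x,y)\leq r\}$, with marginals at most $m$, such that
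\[
\pi\big(A\times(X\setminus A)\big)\geq \kappa\, m(A)\quad\text{whenever } m(A)\leq\tfrac12 .
\]
A sequence $(m_n)$ of probability measures is \emph{diffuse} if $\sup_x m_n(B(x,R))\to0$ for every $R$. We say that $X$ \emph{contains weighted expanders} if for some $r,\kappa>0$ it carries a diffuse sequence of $(r,\kappa)$-expanding measures.
\end{defn}

\begin{introthm}\label{thm:B}
For an arbitrary metric space $X$ the following are equivalent:
\begin{enumerate}
\item $X$ contains no weighted expanders;
\item $X$ coarsely embeds into a Banach space containing no weighted expanders;
\item $X$ coarsely embeds into a Banach space $E(X)$ with average distortion $3$, equivariantly for an affine isometric action of the isometry group of $X$.
\end{enumerate}
\end{introthm}

The difficulty is that linear combinations of points may form expanders even when the points themselves do not. The space $E(X)$ is a completion of the space of finitely supported functions on $X$ with sum zero. Its norm is the $\ell^1$-norm plus averages of seminorms attached to widely separated scales. We show that, for each fixed vector and at most of the scales, these seminorms only see the Euclidean norm of the masses of a few small clusters. A random partition of $X$ rarely breaks a cluster, and this lets us pass from partitions of $X$ to embeddings of $E(X)$.

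The seminorms are built from tent functions, as in the work of Brown and Guentner \cite{BG} and of Haagerup and Przybyszewska \cite{HP}. Adding an $\ell^1$-norm to absorb errors is a device of Vergara \cite{Ver}; see \cite{GVZ} for related results on spaces with Property A. Sums of seminorms over scales also appear in Cheng and Liu's construction of a coarsely universal space of finite cotype \cite{CL}. That space necessarily contains all expanders.

The second step turns average distortion into uniformly continuous maps of degree one between spheres, after a large Euclidean summand has been added (Proposition~\ref{prop:degree}). In \cite{CWZ} such maps are obtained from a uniform embedding of the sphere into a Hilbert space. By Theorem~\ref{thm:D} below, no such embedding is available here.

For groups, the two theorems determine the exact scope of the Kasparov--Yu theorem. They also give a characterisation resembling the Haagerup property.

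\begin{introcor}\label{cor:C}
For a countable group $\Gamma$ the following are equivalent:
\begin{enumerate}
\item $\Gamma$ does not weakly contain an expander;
\item $\Gamma$ coarsely embeds into a Banach space with Property (H);
\item $\Gamma$ has a metrically proper affine isometric action on a Banach space with finite average distortion.
\end{enumerate}
These groups satisfy the strong Novikov conjecture, and their class is closed under extensions.
\end{introcor}

By contrast, coarse embeddability into a Hilbert space does not pass to extensions \cite{AT19}. Finally, we show that none of the spaces covered by \cite{CWZ} can play the role of $\U$, and that the converse of the theorem of \cite{CWZ} fails.

\begin{introthm}\label{thm:D}
Some box space coarsely embeds into $\U$ but does not satisfy (S). In particular, $\U$ has Property (H) although its unit sphere does not uniformly embed into a Hilbert space.
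\end{introthm}

Two questions remain open.

\begin{question}
The definition of Property (H) in \cite{KY} allows maps of degree one, and these are what we construct. Can the maps for $\U$ be chosen to be homeomorphisms?
\end{question}

\begin{question}
Is there a separable Banach space without weighted expanders which coarsely contains every separable metric space without weighted expanders?
\end{question}

\subsection*{Convention}
Banach spaces are real, and measures on metric spaces are finitely supported. Euclidean spaces are finite-dimensional and their norms are written $|\cdot|$. The unit sphere of $Y$ is $S(Y)$. Countable groups carry proper left-invariant metrics.

\section{Preliminaries}\label{sec:prelim}
This section fixes terminology and proves the easy implications of our theorems.

\subsection{Metric spaces and expanders}
We write $B(x,r)$ for the closed ball, $\Nd_r(A)=\{x:d(x,A)\leq r\}$ and $\partial_rA=\Nd_r(A)\setminus A$. A set is \emph{$r$-separated} if its distinct points are at distance greater than $r$. The space $X$ has \emph{bounded geometry} if $\sup_x|B(x,r)|<\infty$ for every $r$. A map $f$ is a \emph{coarse embedding} if $\rho_-(d(x,y))\leq d(f(x),f(y))\leq\rho_+(d(x,y))$ for some non-decreasing unbounded functions $\rho_\pm$.

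An \emph{expander} is a sequence of finite graphs $Z_n$ of uniformly bounded valency such that $|Z_n|\to\infty$ and, for some $c>0$, we have $|\partial_1A|\geq c|A|$ whenever $A\subseteq Z_n$ and $|A|\leq|Z_n|/2$. A metric space $X$ \emph{weakly contains} it if there are uniformly Lipschitz maps $Z_n\to X$ which send the uniform probability measures to a diffuse sequence.

Following \cite{LSZ}, a \emph{sparse} subspace is a disjoint union of non-empty finite sets $X_n$ with $d(X_n,X_k)\to\infty$ as $n+k\to\infty$, $n\neq k$. It \emph{consists of ghostly measured asymptotic expanders} if, for some such decomposition, there are probability measures $m_n$ on $X_n$ with the following two properties. First, $\max_x m_n(x)\to0$. Second, for each $\alpha\in(0,\frac12]$ there are $c_\alpha,R_\alpha>0$ such that $m_n(\partial_{R_\alpha}A)>c_\alpha m_n(A)$ for all $n$ and all $A\subseteq X_n$ with $\alpha\leq m_n(A)\leq\frac12$.

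\begin{lem}\label{lem:basic}
Let $X$ be a metric space.
\begin{enumerate}
\item If $X$ weakly contains an expander, then it contains weighted expanders.
\item If $X$ contains weighted expanders, so does every space into which it coarsely embeds.
\item If $X$ contains no weighted expanders, then for all $r,\kappa,\eps>0$ there is $R$ such that every $(r,\kappa)$-expanding measure gives mass at least $1-\eps$ to some ball of radius $R$.
\item If $m$ and $\pi$ are as in Definition~\ref{defn:weighted}, then every $u\colon\supp(m)\to L^1$ satisfies
\begin{equation}\label{eq:poincare}
\iint\|u(x)-u(y)\|\,dm(x)\,dm(y)\leq\frac1\kappa\int\|u(x)-u(y)\|\,d\pi(x,y).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
If a map takes pairs at distance at most $r$ to pairs at distance at most $r'$, then it takes $(r,\kappa)$-expanding measures to $(r',\kappa)$-expanding ones. The uniform measures on an expander of valency at most $K$ are $(1,c/K)$-expanding, with $\pi$ giving mass $1/(K|Z_n|)$ to each oriented edge. Coarse embeddings preserve diffuseness. This proves (1) and (2).

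For (3), note that an $(r,\kappa)$-expanding measure satisfies
\begin{equation}\label{eq:growth}
m(\partial_rA)\geq\pi\big(A\times(X\setminus A)\big)\geq\kappa\min\{m(A),1-m(A)\}.
\end{equation}
By hypothesis there is $n$ such that each of these measures gives mass at least $1/n$ to some ball of radius $n$. Enlarging the radius by $r$ increases the mass by at least $\kappa\min\{1/n,\eps\}$, until the mass reaches $1-\eps$.

For indicator functions, \eqref{eq:poincare} follows from the second inequality in \eqref{eq:growth}. Integrating over level sets gives it for real functions, and one more integration gives it for $L^1$-valued ones.
\end{proof}

\subsection{Average distortion}
We use two classical facts \cite{BL}. A countable $\ell^1$-sum of separable Hilbert spaces is linearly isometric to a subspace of $L^1$. The space $L^1$ with the metric $\|u-v\|^{1/2}$ embeds isometrically into a Hilbert space. Note also that average distortion passes to subspaces.

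\begin{lem}\label{lem:average}
A normed space with finite average distortion contains no weighted expanders.
\end{lem}

\begin{proof}
Let $D$ be the distortion and $m$ be $(r,\kappa)$-expanding. Applying \eqref{eq:poincare} to the map of Definition~\ref{defn:average} gives $\iint\|x-y\|\,dm\,dm\leq Dr/\kappa$. So some ball of radius $2Dr/\kappa$ has mass at least $\frac12$.
\end{proof}

\subsection{Property (H)}

\begin{defn}[{\cite[Definition 1.1]{KY}}]
A Banach space $Y$ has \emph{Property (H)} if there are increasing sequences of finite-dimensional subspaces $V_n$ of $Y$ and $W_n$ of a Hilbert space, with $\bigcup_nV_n$ dense in $Y$, and a uniformly continuous map $\psi\colon S(\bigcup_nV_n)\to S(\bigcup_nW_n)$ which restricts to a map of degree one $S(V_n)\to S(W_n)$ for each $n$. For \emph{rational Property (H)} the degrees need only be non-zero.
\end{defn}

Let $\psi$ be a map between subsets of unit spheres. Since it is bounded, it is uniformly continuous if and only if for each $\eps>0$ there is $C_\eps$ with
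\begin{equation}\label{eq:uc}
\|\psi(u)-\psi(u')\|\leq\eps+C_\eps\|u-u'\|\quad\text{for all }u,u'.
\end{equation}
Its homogeneous extension $\tilde\psi(tu)=t\psi(u)$, $t\geq0$, then satisfies
\begin{equation}\label{eq:homog}
\|\tilde\psi(y)-\tilde\psi(y')\|\leq\eps\|y\|+(1+2C_\eps)\|y-y'\|.
\end{equation}
Indeed, write $y=tu$, $y'=t'u'$ and $s=\min\{t,t'\}$. The left side is at most $|t-t'|+s\|\psi(u)-\psi(u')\|$, and $s\|u-u'\|\leq2\|y-y'\|$.

The next result is due to \cite{BGLMPS} for coarsely embedded expanders. We include a proof of the form that we need.

\begin{prop}\label{prop:Hexp}
A Banach space with rational Property (H) contains no weighted expanders.
\end{prop}

\begin{proof}
Let $m$ be $(r,\kappa)$-expanding. After moving its support by at most $1$ and increasing $r$ by $2$, we may assume that it is supported in some $V_n$. Define $T\colon V_n\to W_n$ by $T(y)=\int\tilde\psi(y-x)\,dm(x)$. By \eqref{eq:homog}, $\|T(y)-\tilde\psi(y)\|<\|\tilde\psi(y)\|$ when $\|y\|$ is large. Since $\psi$ has non-zero degree, $T$ vanishes at some point $y$.

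Then $u(x)=\tilde\psi(y-x)$ has mean zero and $\|u(x)\|=\|y-x\|$. Put $I=\int\|u\|\,dm$ and $\eps=\kappa/2$. By \eqref{eq:poincare} and \eqref{eq:homog},
\[
I\leq\iint\|u(x)-u(x')\|\,dm\,dm\leq\tfrac12I+(1+2C_\eps)r/\kappa .
\]
Thus $I$ is bounded independently of $m$, and $m(B(y,2I))\geq\frac12$.
\end{proof}

\section{Spaces without expanders}
In this section we partition spaces without weighted expanders. We then show that under bounded geometry the three notions of expander give the same class of spaces. Both proofs use repeated splitting along small cuts, a method going back to Lipton and Tarjan \cite{LT}.

\subsection{Random partitions}

\begin{prop}\label{prop:partition}
Suppose that $X$ contains no weighted expanders. For $r>0$ and $\eps\in(0,1)$ there is $R=R(r,\eps)$ with the following property. For every finite $F\subseteq X$ and every probability measure $m$ on $F$, there is a random partition $\Pt$ of $F$ such that:
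\begin{enumerate}
\item any two points at distance at most $r$ lie in different parts with probability at most $\eps$;
\item every part $A$ satisfies $m(A)\leq\eps$ or $\diam(A)\leq R$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\kappa=\eps/(8(1+\log_2(2/\eps)))$, and let $R/2$ be the radius given by Lemma~\ref{lem:basic}(3) for $r,\kappa,\eps/8$. Let $\pi$ be a symmetric probability measure on the pairs of points of $F$ at distance at most $r$. By the minimax theorem for finite games, it suffices to find a partition satisfying (2) for which the separated pairs have $\pi$-mass at most $\eps$.

Let $\mu$ be the sum of $m$ and the marginal of $\pi$, so $\mu(F)=2$. Start with the partition $\{F\}$. As long as some part $A$ with $\mu(A)>\eps$ has a subset $A'$ with
\[
\mu(A')\leq\mu(A)/2\quad\text{and}\quad\pi\big(A'\times(A\setminus A')\big)<\kappa\mu(A'),
\]
split $A$ into $A'$ and $A\setminus A'$. This separates pairs of mass less than $2\kappa\mu(A')$. A given point belongs to the set $A'$ at most $1+\log_2(2/\eps)$ times. So the total separated mass is at most $4\kappa(1+\log_2(2/\eps))=\eps/2$.

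When the process stops, the normalised restriction of $\mu$ to any part $A$ with $\mu(A)>\eps$ is $(r,\kappa)$-expanding, as witnessed by $\pi|_{A\times A}/\mu(A)$. Choose a ball $B_A$ of radius $R/2$ with $\mu(A\setminus B_A)\leq\frac\eps8\mu(A)$, and split $A$ into $A\cap B_A$ and $A\setminus B_A$. The sets $A\setminus B_A$ have total $\mu$-mass at most $\eps/4$. Hence (2) holds, and the additional separated mass is at most $\eps/2$.
\end{proof}

\subsection{The case of bounded geometry}

\begin{prop}\label{prop:bg}
For a metric space $X$ with bounded geometry the following are equivalent:
\begin{enumerate}
\item $X$ does not weakly contain an expander;
\item no sparse subspace of $X$ consists of ghostly measured asymptotic expanders;
\item $X$ contains no weighted expanders.
\end{enumerate}
\end{prop}

\begin{proof}
We use two auxiliary conditions.
\begin{itemize}
\item[(a)] For all $r,\kappa>0$ there is $n$ such that every finite $F\subseteq X$ with $|F|>n$ has a subset $A$ with $0<|A|\leq|F|/2$ and $|F\cap\partial_rA|\leq\kappa|A|$.
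\item[(b)] For all $r>0$ and $\eps\in(0,\frac14)$, every probability measure $m$ with sufficiently small atoms admits a set $A\subseteq\supp(m)$ with $\frac14\leq m(A)\leq\frac12$ and $m(\partial_rA)\leq\eps$.
\end{itemize}
Condition (b) implies (2) by definition, and it implies (3) by \eqref{eq:growth}. Also (3) implies (1) by Lemma~\ref{lem:basic}. It remains to show that each of (1) and (2) implies (a), and that (a) implies (b). The \emph{$r$-graph} of a set joins its distinct points at distance at most $r$.

Suppose that (a) fails for $r$ and $\kappa$, as witnessed by sets $F_n$ with $|F_n|\to\infty$. Their $r$-graphs form an expander, and the inclusions into $X$ show that (1) fails. Passing to a subsequence, we may define inductively
\[
X_n=F_n\setminus\Nd_n(X_1\cup\dots\cup X_{n-1})\quad\text{with}\quad|X_n|\geq|F_n|/2 .
\]
Then $\bigsqcup_nX_n$ is sparse. Let $m_n$ be the uniform probability measure on $X_n$. Given $\alpha\in(0,\frac12]$, put $\alpha'=\min\{\alpha/2,1/8\}$ and choose an integer $t$ with $(1+\kappa)^t\alpha'>\frac12$. The $tr$-neighbourhood of a subset of $F_n$ with at least $\alpha'|F_n|$ points contains more than half of $F_n$. So two such subsets are at distance at most $2tr$. If $A\subseteq X_n$ and $\alpha\leq m_n(A)\leq\frac12$, it follows that $m_n(X_n\setminus\Nd_{2tr}(A))<\frac14$. Hence $m_n(\partial_{2tr}A)>\frac14\geq\frac12m_n(A)$, and (2) fails.

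Now assume (a), and fix $r$ and $\eps$. Put $N=\sup_x|B(x,r)|$, $q=\lceil2/\eps\rceil$, $\Lambda=(2N)^q$ and $\delta=\eps/(4\Lambda)$. Let $n$ be given by (a) for $\kappa=\delta/(1+\log_2(1/\delta))$. We claim that after discarding at most $\delta|F|$ points, any finite set $F$ falls into pieces at mutual distance greater than $r$, each with at most $\max\{n,\delta|F|\}$ points. To see this, repeatedly apply (a) to a piece which is too large, discard the boundary of the resulting subset $A$, and charge $\kappa$ to each point of $A$. No point is charged more than $1+\log_2(1/\delta)$ times, which proves the claim.

Let $m$ be a probability measure with atoms at most $\eps/n$, and let $T$ be the adjacency matrix of the $r$-graph of $\supp(m)$. The measure $w=\sum_{k\geq0}(2N)^{-k}T^km$ dominates $m$ and has mass at most $2$. It also satisfies $w(x)\geq w(y)/(2N)$ for adjacent $x,y$. Therefore $\ell(x)=\lfloor\log_{2N}w(x)\rfloor$ changes by at most $1$ along edges.

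Choose a residue $b$ modulo $q$ with $m(\{\ell\equiv b\})\leq\eps/2$, and discard this set. The bands $F_i=\{b+iq<\ell<b+(i+1)q\}$ are at mutual distance greater than $r$. On each band $w$ varies by a factor of at most $\Lambda$. So any $\delta|F_i|$ points of $F_i$ have $m$-mass at most $\delta\Lambda w(F_i)=\eps w(F_i)/4$. Apply the claim to every band. We obtain pieces at mutual distance greater than $r$, each of $m$-mass at most $\eps$, with total mass at least $1-\eps$. A suitable union $A$ of pieces has $\frac14\leq m(A)\leq\frac12$, and $\partial_rA$ meets no piece. This proves (b).
\end{proof}

\section{Linearisation}
This section contains the construction of the space $E(X)$ in Theorem~\ref{thm:B}.

\subsection{Seminorms which see only clusters}
For $c\in X$ and $r>0$, let $\varphi^r_c(x)=\max\{0,1-d(c,x)/r\}$. For a finitely supported function $\nu\colon X\to\R$, put
\[
\|\nu\|_{(r)}=\sup\Big\{\Big(\sum_{c\in S}\langle\nu,\varphi^r_c\rangle^2\Big)^{1/2}:S\subseteq X\text{ finite and $2r$-separated}\Big\}.
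\]
The balls $B(c,r)$, $c\in S$, are disjoint. In particular at most two terms are non-zero when $\nu=\delta_x-\delta_y$. So
\begin{equation}\label{eq:dipole}
\|\delta_x-\delta_y\|_{(r)}\leq2d(x,y)/r,\qquad\text{and}\qquad\|\delta_x-\delta_y\|_{(r)}\geq1\ \text{ if }d(x,y)\geq r,
\end{equation}
where the second inequality uses $S=\{x\}$. Below, $|\nu|$ is regarded as a measure and $\chi_A$ is the indicator function of $A$.

\begin{defn}\label{defn:cluster}
Let $F\subseteq X$ be finite, $0<\rho\leq r$ and $\eps>0$. A seminorm $N$ on $\R^F$ is \emph{$(\rho,r,\eps)$-clustering} if:
\begin{itemize}
\item[(i)] $N(\nu)^2\leq(|\nu|\times|\nu|)\{(x,y):d(x,y)\leq2r\}$, so that in particular $N(\nu)\leq\|\nu\|_1$;
\item[(ii)] $N(\delta_x-\delta_y)\leq4\eps$ whenever $d(x,y)\leq2\rho$;
\item[(iii)] $N(\nu)=\|\nu\|_2$ whenever $\supp(\nu)$ is $2r$-separated.
\end{itemize}
\end{defn}

\begin{lem}\label{lem:examples}
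Let $\eps\in(0,1)$ and $0<2\rho\leq\eps r$. Let $\Pt$ be a random partition of $F$ which separates any two points at distance at most $2\rho$ with probability at most $\eps$. Then the seminorm
\[
N_\Pt(\nu)=\E_\Pt\Big(\sum_{A\in\Pt}\|\chi_A\nu\|_{(r)}^2\Big)^{1/2}
\]
is $(\rho,r,\eps)$-clustering. In particular, taking $\Pt=\{F\}$, so is $\|\cdot\|_{(r)}$.
\end{lem}

\begin{proof}
For $2r$-separated $S$ we have
\[
\sum_{c\in S}\langle\nu,\varphi_c^r\rangle^2\leq\sum_{c\in S}|\nu|(B(c,r))^2\leq(|\nu|\times|\nu|)\{d\leq2r\}.
\]
Applying this to each $\chi_A\nu$ and summing gives (i). If $d(x,y)\leq2\rho$, then \eqref{eq:dipole} and (i) give $N_\Pt(\delta_x-\delta_y)\leq2\eps+2\eps$, which is (ii). In (iii), the upper bound follows from (i). The lower bound follows by taking $S=\supp(\chi_A\nu)$ in each term.
\end{proof}

The key observation is that two clustering seminorms almost agree on $\nu$, unless $|\nu|\times|\nu|$ has substantial mass at distances between $\rho$ and $3r$.

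\begin{lem}\label{lem:unique}
Let $N,N'$ be $(\rho,r,\eps)$-clustering seminorms on $\R^F$. Let $\|\nu\|_1=1$ and $e=(|\nu|\times|\nu|)\{\rho<d\leq3r\}$. Then
\[
|N(\nu)-N'(\nu)|\leq2\big(4\eps+e/\eps+\sqrt{\eps+e}\,\big).
\]
\end{lem}

\begin{proof}
Call $x\in F$ \emph{heavy} if $|\nu|(B(x,\rho))>\eps$. Let $S$ be a maximal $2r$-separated set of heavy points, possibly empty. Write $\nu=\nu_1+\nu_2+\nu_3$ by restricting $\nu$ to the three regions
\[
d(x,S)\leq2\rho,\qquad2\rho<d(x,S)\leq2r,\qquad d(x,S)>2r .
\]
Move the mass of $\nu_1$ at each point to a nearest point of $S$, and call the result $\nu_0$. Then $N(\nu_1-\nu_0)\leq4\eps$ by (ii), and $N(\nu_0)=\|\nu_0\|_2$ by (iii).

If $x$ is in the second region and $c\in S$ is nearest to it, then $\rho<d(x,y)\leq3r$ for all $y\in B(c,\rho)$. Since $c$ is heavy, this gives $\eps\|\nu_2\|_1\leq e$. Hence $N(\nu_2)\leq e/\eps$.

By maximality of $S$, no point of the third region is heavy. So (i) gives
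\[
N(\nu_3)^2\leq\sum_x|\nu_3(x)|\cdot|\nu|(B(x,\rho))+e\leq\eps+e .
\]
Therefore $N(\nu)$ differs from $\|\nu_0\|_2$ by at most $4\eps+e/\eps+\sqrt{\eps+e}$. The same holds for $N'$, because $\nu_0$ does not depend on the seminorm.
\end{proof}

Next we embed $N_\Pt$ into $L^1$ on average.

\begin{lem}\label{lem:onescale}
Let $\eps\in(0,1)$. Let $f$ be a random vector in $\R^F$ taking finitely many values, with $\E f=0$ and $\E\|f\|_1=1$, and put $m(x)=\E|f(x)|$. Let $\Pt$ be a random partition of $F$ all of whose parts satisfy $m(A)\leq\eps$ or $\diam(A)\leq\eps r$. Then there is $\Psi\colon\R^F\to L^1$ with $\Psi(0)=0$ such that
\[
\|\Psi(\nu)-\Psi(\nu')\|\leq N_\Pt(\nu-\nu')\quad\text{and}\quad\E\|\Psi(f)-\E\Psi(f)\|\geq\E N_\Pt(f)-4\sqrt\eps .
\]
\end{lem}

\begin{proof}
Fix a value of $\Pt$ and a point $x_A$ in each part $A$. Define $\Psi_\Pt=(\psi_A)_A\colon\R^F\to\ell^2(\Pt)$ by
\[
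\psi_A(\nu)=\begin{cases}\|\chi_A\nu\|_{(r)},&\text{if }m(A)\leq\eps;\\ \langle\chi_A\nu,\varphi^r_{x_A}\rangle,&\text{otherwise.}\end{cases}
\]
In both cases $|\psi_A(\nu)-\psi_A(\nu')|\leq\|\chi_A(\nu-\nu')\|_{(r)}$.

In the second case $\diam(A)\leq\eps r$. Writing $\nu(A)=\sum_{x\in A}\nu(x)$, we then have $|\psi_A(\nu)-\nu(A)|\leq\eps\|\chi_A\nu\|_1$. By \eqref{eq:dipole} we also have $\|\chi_A\nu-\nu(A)\delta_{x_A}\|_{(r)}\leq2\eps\|\chi_A\nu\|_1$. Thus $\|\chi_A\nu\|_{(r)}\leq|\psi_A(\nu)|+3\eps\|\chi_A\nu\|_1$ for every part, and so
\[
|\Psi_\Pt(\nu)|\geq\Big(\sum_A\|\chi_A\nu\|_{(r)}^2\Big)^{1/2}-3\eps\|\nu\|_1 .
\]
Moreover, $\E\psi_A(f)=0$ in the second case, while $0\leq\E\psi_A(f)\leq m(A)\leq\eps$ in the first. Hence $|\E\Psi_\Pt(f)|^2\leq\eps\sum_Am(A)=\eps$.

Now let $\Psi=(\Psi_\Pt)_\Pt$, with values in the $\ell^1$-sum of the spaces $\ell^2(\Pt)$ weighted by the probabilities of the partitions. This sum is isometric to a subspace of $L^1$. Averaging the above estimates over $\Pt$ proves the lemma.
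\end{proof}

\subsection{The Banach space $E(X)$}
Suppose that $X$ contains no weighted expanders, and let $R(\cdot,\cdot)$ be as in Proposition~\ref{prop:partition}. For $k\geq1$ put $\eps_k=(140\cdot2^k)^{-2}$ and $L_k=\eps_k^{-2}$, so that $\sum_k\sqrt{\eps_k}=\frac1{140}$. For $1\leq j\leq L_k$ define scales by
\[
\rho_{k,1}=2^k,\qquad r_{k,j}=\eps_k^{-1}\max\{2\rho_{k,j},\,R(2\rho_{k,j},\eps_k)\},\qquad\rho_{k,j+1}=3r_{k,j}.
\]
On the space $M_0(X)$ of finitely supported real functions with sum zero, put
\begin{equation}\label{eq:norm}
\|\nu\|=\|\nu\|_1+\sum_{k\geq1}\frac1{L_k}\sum_{j=1}^{L_k}\|\nu\|_{(r_{k,j})}.
\end{equation}
Since $r_{k,j}\geq2^k$, the inequalities \eqref{eq:dipole} give
\begin{equation}\label{eq:coarse}
\big|\{k:r_{k,L_k}\leq d(x,y)\}\big|\leq\|\delta_x-\delta_y\|\leq2+2d(x,y).
\end{equation}
In particular \eqref{eq:norm} is finite. We let $E(X)$ be the completion of $M_0(X)$.

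\begin{thm}\label{thm:linear}
The Banach space $E(X)$ has average distortion $3$.
\end{thm}

\begin{proof}
Finite subsets of $E(X)$ embed into $M_0(X)$ with bi-Lipschitz distortion arbitrarily close to $1$. So it suffices to show that $M_0(X)$ has average distortion $11/4$.

Let $f$ be a non-constant random vector with values in a finite set $T\subseteq M_0(X)$. After translating and rescaling, $\E f=0$ and $\E\|f\|_1=1$. Let $F$ be the union of the supports of the elements of $T$, and put $m(x)=\E|f(x)|$. Apply Proposition~\ref{prop:partition} with parameters $2\rho_{k,j}$ and $\eps_k$ to obtain a random partition of $F$. Let $N_{k,j}$ and $\Psi_{k,j}$ be the seminorm and the map which Lemmas~\ref{lem:examples} and~\ref{lem:onescale} attach to it at the scale $r_{k,j}$. For $\nu\in\R^F$ with sum zero, put
\[
\|\nu\|'=\|\nu\|_1+\sum_{k\geq1}\frac1{L_k}\sum_{j=1}^{L_k}N_{k,j}(\nu).
\]

We compare this with \eqref{eq:norm}. Fix $k$ and a vector $\nu$ with $\|\nu\|_1=1$. The intervals $(\rho_{k,j},3r_{k,j}]$ are disjoint. So the numbers $e_j=(|\nu|\times|\nu|)\{\rho_{k,j}<d\leq3r_{k,j}\}$ have average at most $1/L_k=\eps_k^2$. By Lemma~\ref{lem:unique} and concavity,
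\[
\frac1{L_k}\sum_j\big|N_{k,j}(\nu)-\|\nu\|_{(r_{k,j})}\big|\leq2\Big(5\eps_k+\sqrt{\eps_k+\eps_k^2}\Big)\leq14\sqrt{\eps_k}.
\]
Summing over $k$ and rescaling, we obtain for \emph{every} $\nu\in\R^F$ with sum zero that
\begin{equation}\label{eq:compare}
\big|\,\|\nu\|'-\|\nu\|\,\big|\leq\tfrac1{10}\|\nu\|_1 .
\end{equation}

Define $\Phi(\nu)=\big(\nu,(L_k^{-1}\Psi_{k,j}(\nu))_{k,j}\big)$, with values in the $\ell^1$-sum of $\ell^1(F)$ and countably many copies of $L^1$. It is $1$-Lipschitz for $\|\cdot\|'$, and hence $\frac{11}{10}$-Lipschitz for $\|\cdot\|$. By Lemma~\ref{lem:onescale}, \eqref{eq:compare} and $\E\|f\|\geq1$,
\[
\E\|\Phi(f)-\E\Phi(f)\|\geq\E\|f\|'-\tfrac4{140}\geq\E\|f\|-\tfrac15\geq\tfrac45\,\E\|f\| .
\]
The left side is at most $\E\|\Phi(f)-\Phi(f')\|$ by Jensen's inequality, and $\E\|f\|\geq\frac12\E\|f-f'\|$. So $\frac{10}{11}\Phi$ witnesses average distortion $11/4$.
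\end{proof}

\section{Maps of degree one}
In this section we pass from average distortion to maps of degree one. We first construct a map which depends on a parameter in a very large Euclidean ball. We then fold that ball into a bounded region of a Euclidean space of higher dimension.

\subsection{Folding a large ball}
Put $a=\frac1{20}$, and let $B_H(a)$ denote the closed ball of radius $a$ about the origin of $H$.

\begin{lem}\label{lem:fold}
For every closed ball $D\subseteq\R^p$ there are a Euclidean space $H$ and a continuous map $\Theta\colon D\times B_H(a)\to H\oplus\R^p$ with $|\Theta|\leq1+a$ and with the following property. If $\Delta=|\Theta(\theta,w)-\Theta(\theta',w')|$ is less than $\frac14$, then $|\theta-\theta'|\leq4\Delta$ and $|w-w'|\leq7\Delta$.
\end{lem}

\begin{proof}
Choose an integer $n\geq 1$ with $\sqrt n\geq\diam(D)$. Let $\omega$ be a random vector in $\R^p$, defined on a finite probability space $\Omega$, whose coordinates are independent sums of $n$ random signs divided by $\sqrt n$. Then $\E\langle\omega,v\rangle^2=|v|^2$ and $\E\langle\omega,v\rangle^4\leq3|v|^4$. For $|v|\leq\sqrt n$ we also have
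\[
\E e^{i\langle\omega,v\rangle}=\prod_l\cos^n(v_l/\sqrt n)\leq e^{-|v|^2/2}.
\]
Let $H=L^2(\Omega;\mathbb C)$, regarded as a real Euclidean space. Put $\gamma(\theta)=e^{i\langle\omega,\theta\rangle}$. Its derivative $\tau_\theta v=i\langle\omega,v\rangle\gamma(\theta)$ is a linear isometry $\R^p\to H$. For $\theta,\theta'\in D$ and $t=|\theta-\theta'|$, the moment bounds and the Cauchy--Schwarz inequality give
\begin{gather*}
2-2e^{-t^2/2}\leq|\gamma(\theta')-\gamma(\theta)|^2\leq t^2,\\
|\gamma(\theta')-\gamma(\theta)-\tau_\theta(\theta'-\theta)|\leq\tfrac{\sqrt3}2t^2,\qquad\|\tau_{\theta'}-\tau_\theta\|\leq\sqrt3\,t .
\end{gather*}
The map $U_\theta w=(w-\tau_\theta\tau_\theta^*w,\ \tau_\theta^*w)$ is a linear isometry $H\to H\oplus\R^p$, and $\|U_{\theta'}-U_\theta\|\leq3\sqrt3\,t\leq6t$. Define
\[
\Theta(\theta,w)=(\gamma(\theta),0)+U_\theta w .
\]

If $t\geq\frac12$, then $\Delta\geq(2-2e^{-1/8})^{1/2}-2a>\frac14$. So we may assume $t<\frac12$. The contraction $(h,v)\mapsto\tau_\theta^*h$ vanishes on the range of $U_\theta$. Applying it to $\Theta(\theta',w')-\Theta(\theta,w)$ gives
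\[
\Delta\geq t-\tfrac{\sqrt3}2t^2-6at\geq t/4 .
\]
Finally, $|w-w'|=|U_\theta(w-w')|\leq\Delta+t+6at\leq7\Delta$.
\end{proof}

\subsection{From average distortion to degree one}

\begin{prop}\label{prop:degree}
There is an absolute constant $C$ with the following property. Let $V$ be a non-zero finite-dimensional normed space with average distortion $3$, and let $0<\eta\leq10^{-3}$. Then there are a Euclidean space $K$ and a continuous map $\psi$ of degree one from $S(V\oplus_2K)$ to the Euclidean unit sphere of the same dimension, such that
\[
|\psi(y)-\psi(y')|\leq C\big(\|y-y'\|^{1/2}+\eta^{1/2}\big)\quad\text{for all }y,y'.
\]
\end{prop}

\begin{proof}
Let $B$ be the closed unit ball of $V$. Choose a finite set $I\subseteq B$ whose open $\eta$-balls cover $B$. Let $\lambda\colon B\to\R^I$ be a partition of unity subordinate to this cover. Let $\beta\colon\R^I\to V$ be the linear map sending the basis vector $e_i$ to $i$. Then $\|\beta\lambda(x)-x\|\leq\eta$, and $\beta$ is onto by Riesz's lemma. Put $P=\ker\beta$ and $I'=\{i\in I:\|i\|\geq\frac34\}$.

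Call a positive semidefinite quadratic form $Q$ on $\R^I$ \emph{admissible} if $Q(e_i-e_{i'})\leq\|i-i'\|$ for all $i,i'\in I$. The admissible forms make up a convex set. Since each of them is a convex function, it satisfies
\begin{equation}\label{eq:Q}
Q(\lambda(x)-\lambda(x'))\leq\|x-x'\|+2\eta,\qquad Q(\lambda(x)-e_i)\leq\|x-i\|+\eta .
\end{equation}

\emph{Step I. For each $\theta\in P$ there is an admissible $Q$ with $Q(e_i-\theta)>\frac1{36}$ for all $i\in I'$.}

Suppose not. Then the convex set of vectors $(Q(e_i-\theta))_{i\in I'}$ is disjoint from $(\frac1{36},\infty)^{I'}$. By the separation theorem, there is a random element $f$ of $I'$ such that $\E Q(e_f-\theta)\leq\frac1{36}$ for every admissible $Q$.

If $\E\|f-f'\|\geq\frac14$, take $\Phi\colon I\to L^1$ from Definition~\ref{defn:average}. Choose vectors $\xi_i$ in a Hilbert space with $\|\xi_i-\xi_{i'}\|^2=\|\Phi(i)-\Phi(i')\|$. Then $Q(u)=\|\sum_iu_i\xi_i\|^2$ is admissible. The mean square distance from $\xi_f$ to any fixed vector is at least its variance, so
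\[
\E Q(e_f-\theta)\geq\tfrac12\,\E\|\xi_f-\xi_{f'}\|^2\geq\tfrac1{24}.
\]
If instead $\E\|f-f'\|<\frac14$, then $\|\E f\|\geq\frac34-\frac14=\frac12$. Let $x^*$ be a norming functional for $\E f$. The form $Q(u)=\frac12x^*(\beta u)^2$ is admissible because $\diam(B)=2$, and $\E Q(e_f-\theta)=\frac12\E\, x^*(f)^2\geq\frac18$. Both cases give a contradiction.

\emph{Step II. A map with parameters.}

Fix a linear right inverse $s$ of $\beta$. Let $D\subseteq P$ be a closed Euclidean ball about $0$ whose radius exceeds both $1+\eta^{-1/2}$ and $\max_B|s|$. The inequalities of Step I are open conditions on $\theta$ and convex conditions on $Q$. So a partition of unity on $D$ gives admissible forms $Q_\theta$ which satisfy them and depend continuously on $\theta\in D$. Let $A_\theta$ be the positive definite matrix with $|A_\theta u|^2=Q_\theta(u)+\eta|u|^2$. Define a continuous map
\[
G\colon B\times D\to\R^I,\qquad G(x,\theta)=A_\theta(\lambda(x)-\theta).
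\]

We claim that $|G|\geq a$ on the boundary of $B\times D$. If $\|x\|=1$, choose $i\in I$ with $\|x-i\|<\eta$. Then $i\in I'$, and \eqref{eq:Q} gives $|G(x,\theta)|\geq\frac16-\sqrt{2\eta}>a$. If $\theta\in\partial D$, then $|G(x,\theta)|\geq\sqrt\eta\,(|\theta|-1)\geq1$.

Next, $G$ has degree $\pm1$ at the origin. To see this, first deform $A_\theta$ linearly to the identity, and then deform $\lambda$ linearly to $s$. The first homotopy does not change the zero set. The second has no zero with $\|x\|=1$, since $\beta$ sends its values to within $\eta$ of $x$. It has no zero with $\theta\in\partial D$, by the choice of the radius. The final map $(x,\theta)\mapsto s(x)-\theta$ is a linear isomorphism $V\oplus P\to\R^I$.

By \eqref{eq:Q}, $|G(x,\theta)-G(x',\theta)|^2\leq\|x-x'\|+4\eta$. By compactness, $|G(x,\theta)-G(x,\theta')|\leq\sqrt\eta+C'|\theta-\theta'|$ for some $C'>0$. We now identify $P$ with $\R^p$ by a linear map which multiplies lengths by $C'$. Then $D$ is a ball in $\R^p$, and
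\begin{equation}\label{eq:G}
|G(x,\theta)-G(x',\theta')|\leq\|x-x'\|^{1/2}+|\theta-\theta'|+3\sqrt\eta .
\end{equation}

\emph{Step III. Folding the parameters.}

Take $H$ and $\Theta$ from Lemma~\ref{lem:fold}. Put $\Pi=B\times D\times B_H(a)$ and $Z=V\oplus_2H\oplus_2\R^p$. Both have dimension $M=|I|+\dim H$. The map $\iota(x,\theta,w)=(x,\Theta(\theta,w))$ is a continuous injection of $\Pi$ into the open ball of radius $2$ in $Z$. By invariance of domain, the image $O$ of the interior of $\Pi$ is open. Its boundary therefore lies in $\iota(\partial\Pi)$.

Let $q\colon\R^I\oplus H\to S^M$ send the open ball of radius $a$ homeomorphically onto the complement of a point $*$, and send everything else to $*$. A rescaled exponential map does this with Lipschitz constant at most $4/a$. Define $g\colon Z\to S^M$ by
\[
g(\iota(x,\theta,w))=q(G(x,\theta),w),\qquad g=*\ \text{ outside }O .
\]
The two formulas agree on $\iota(\partial\Pi)$, so $g$ is continuous. Its extension to $Z\cup\{\infty\}$ is a composition $Z\cup\{\infty\}\to\Pi/\partial\Pi\to S^M$. The first map collapses the complement of the open cell $O$, and so has degree $\pm1$. The second has degree $\pm1$ by Step II.

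Let $z,z'\in Z$ and $t=\|z-z'\|<\frac14$. If both points lie in $\iota(\Pi)$, then Lemma~\ref{lem:fold} and \eqref{eq:G} give
\begin{equation}\label{eq:g}
|g(z)-g(z')|\leq\tfrac4a\big(\sqrt t+11t+3\sqrt\eta\big).
\end{equation}
If $z\in O$ and $z'\notin\iota(\Pi)$, replace $z'$ by a point of $\partial O$ on the segment between them. This does not change $g(z')$, so \eqref{eq:g} still holds. If neither point lies in $O$, it is trivial.

\emph{Step IV. Passing to the sphere.}

Let $K=H\oplus\R^p\oplus\R$, so that $V\oplus_2K=Z\oplus_2\R$. For a unit vector $(z,h)$, put $\psi(z,h)=g(4z)$ if $h\geq0$, and $\psi(z,h)=*$ otherwise. Then $\psi=*$ wherever $h\leq\frac12$. The upper hemisphere projects homeomorphically onto the unit ball of $Z$, so $\psi$ has degree $\pm1$. After a reflection of $S^M$, the degree is $1$. Two unit vectors at distance less than $\frac1{16}$ either both have $h\geq0$ or are both sent to $*$. So \eqref{eq:g} gives the required estimate for such pairs. For all other pairs it holds as soon as $C\geq8$.
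\end{proof}

\section{Proofs of the main theorems}

\subsection{Arbitrary metric spaces}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The implications (3)$\Rightarrow$(2)$\Rightarrow$(1) are Lemma~\ref{lem:average} and Lemma~\ref{lem:basic}(2). Assume (1) and fix $x_0\in X$. By \eqref{eq:coarse}, the map $J(x)=\delta_x-\delta_{x_0}$ is a coarse embedding into $E(X)$. This space has average distortion $3$ by Theorem~\ref{thm:linear}.

An isometry $g$ of $X$ acts linearly on $M_0(X)$ by $\delta_x\mapsto\delta_{gx}$, and preserves every term of \eqref{eq:norm}. Thus $\nu\mapsto g\nu+J(gx_0)$ defines an affine isometric action on $E(X)$, and $J$ is equivariant for it.
\end{proof}

\subsection{The universal space}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Subsets of the Banach--Mazur compacta are separable. So we can choose non-zero finite-dimensional spaces $E_1,E_2,\dots$ with average distortion $3$ such that every space of this kind is $2$-isomorphic to some $E_k$. Apply Proposition~\ref{prop:degree} to $E_k$ with $\eta_k=10^{-3}/k$. This gives spaces $Y_k=E_k\oplus_2K_k$ and maps $\psi_k$ from $S(Y_k)$ to the spheres of Euclidean spaces $H_k$. Define
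\[
\U=\Big(\bigoplus_{k\geq1}Y_k\Big)_{\ell^2}.
\]
This space is separable and reflexive.

Each $\psi_k$ is uniformly continuous by compactness. Since $\eta_k\to0$, it follows that for each $\eps$ all the maps $\psi_k$ satisfy \eqref{eq:uc} with one constant $C_\eps$. The map $(y_k)_k\mapsto(\tilde\psi_k(y_k))_k$ from $\U$ to the Hilbert space $\bigoplus_kH_k$ preserves norms. It satisfies \eqref{eq:homog} by Minkowski's inequality, so it is uniformly continuous on $S(\U)$. Its restriction to $S(Y_1\oplus\dots\oplus Y_n)$ is the join of $\psi_1,\dots,\psi_n$, which has degree one. Hence $\U$ has Property (H).

By Proposition~\ref{prop:bg}, each of (1) and (2) says that $X$ contains no weighted expanders. This is equivalent to (3), by Theorem~\ref{thm:B} and Lemma~\ref{lem:average}. Clearly (4) implies (5). Also (5) implies (1), by Proposition~\ref{prop:Hexp} and Lemma~\ref{lem:basic}.

It remains to prove (1)$\Rightarrow$(4). The set $J(X)\subseteq E(X)$ is locally finite. Each of its finite subsets spans a space with average distortion $3$, and so embeds into $\U$ with bi-Lipschitz distortion at most $2$. By a theorem of Ostrovskii \cite{Ost}, a locally finite metric space bi-Lipschitz embeds into a Banach space as soon as its finite subsets do so with uniformly bounded distortion. So $J(X)$ bi-Lipschitz embeds into $\U$, and $X$ coarsely embeds into $\U$.
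\end{proof}

\subsection{Groups}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
The equivalence of (1) and (2) is part of Theorem~\ref{thm:A}. Proposition~\ref{prop:bg} and Theorem~\ref{thm:B}, applied to left translations, give (1)$\Rightarrow$(3). Orbit maps of metrically proper isometric actions are coarse embeddings, so (3)$\Rightarrow$(1) by Theorem~\ref{thm:A}. Every countable group satisfying (2) satisfies the strong Novikov conjecture by \cite[Theorem 1.2]{KY}.

Now let $N$ be a normal subgroup of $\Gamma$, and suppose that neither $N$ nor $\Gamma/N$ contains weighted expanders. Give $\Gamma/N$ the quotient metric. Let $m$ be an $(r,\kappa)$-expanding measure on $\Gamma$ with associated measure $\pi$, and fix $0<\eps<\frac12\min\{\kappa,1\}$. Apply Proposition~\ref{prop:partition} to the image of $m$ in $\Gamma/N$, and pull the partition back to $\supp(m)$. Each part of mass greater than $\eps$ lies in a left translate of $\Nd_R(N)$. This neighbourhood is coarsely equivalent to $N$. So we can apply Proposition~\ref{prop:partition} again to each such part, with the normalised restriction of $m$.

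The resulting random partition separates any pair at distance at most $r$ with probability at most $2\eps$. Its parts have mass at most $\eps$ or diameter at most some $R'$ independent of $m$. For some value of the partition, the separated pairs have $\pi$-mass at most $2\eps<\kappa$. By expansion, one of the parts then has mass greater than $\frac12$, and hence diameter at most $R'$. Thus no sequence of $(r,\kappa)$-expanding measures on $\Gamma$ is diffuse. By Proposition~\ref{prop:bg}, the class is closed under extensions.
\end{proof}

\section{Examples}
Theorem~\ref{thm:A} applies to the box spaces of Arzhantseva--Tessera and Delabie--Khukhro, which satisfy (E) but not (C) \cite[Section 7]{LSZ}. Corollary~\ref{cor:C} applies to the groups of \cite{AT19}, and more generally to all iterated extensions of groups which coarsely embed into $L^p$-spaces.

We finish by showing that the first of these examples fails (S). Transferring spectral gaps along maps of spheres is a standard technique (see \cite{Mim}); here we apply it to a relative spectral gap.

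\begin{proof}[Proof of Theorem~\ref{thm:D}]
The example of \cite[Theorem 7.1]{AT15} is a box space $X=\bigsqcup_nG_n$ of a finitely generated group $G$, and it does not weakly contain an expander. The group $G$ has an infinite normal subgroup $N$ such that $(G,N)$ has relative Property (T). This means that every almost invariant sequence of unit vectors in an orthogonal representation of $G$ is almost invariant uniformly on $N$. By Theorem~\ref{thm:A}, $X$ coarsely embeds into $\U$.

Suppose that $f\colon X\to Y$ is a coarse embedding into a Banach space, and that $\psi$ is a uniform embedding of $S(Y)$ into a Hilbert space $\mathcal H$. Composing with the embedding given by the Gaussian kernel, we may assume that $\psi$ takes values in $S(\mathcal H)$. Give $G_n$ the uniform probability measure, and let $\sigma$ denote right translation on $L^2(G_n;Y)$ and on $L^2(G_n;\mathcal H)$. Let $M_n$ be the average of $\sigma$ over the image of $N$ in $G_n$. It commutes with $\sigma$ because $N$ is normal.

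Put $f_n=f|_{G_n}$ and $b_n=f_n-M_nf_n$. For each $g\in G$, the norms $\|\sigma(g)b_n-b_n\|$ are bounded independently of $n$. For $h\in N$ we have
\[
2\|b_n\|\geq\|\sigma(h)b_n-b_n\|=\|\sigma(h)f_n-f_n\|\geq\rho_-(|h|)
\]
for all large $n$, where $|h|$ is the word length in $G$. Since $N$ is infinite, $\|b_n\|\to\infty$. Hence the unit vectors $v_n=b_n/\|b_n\|$ are almost invariant, and $M_nv_n=0$.

By \eqref{eq:homog}, the unit vectors $u_n=\tilde\psi\circ v_n$ in $\bigoplus_nL^2(G_n;\mathcal H)$ are almost invariant as well. Relative Property (T) gives $\sup_{h\in N}\|\sigma(h)u_n-u_n\|\to0$. Applying \eqref{eq:homog} to $\psi^{-1}$, we get $\sup_{h\in N}\|\sigma(h)v_n-v_n\|\to0$. Averaging over the image of $N$ yields $1=\|M_nv_n-v_n\|\to0$, a contradiction.
\end{proof}

\end{document}
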